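\documentclass[11pt,a4paper,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lem}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\Ch}{{*\mathbb{CP}^2}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\Sk}{\mathfrak{S}_k}
\newcommand{\wid}[1]{\widetilde{#1}}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Fact}{Fact}
\DeclareMathOperator{\Proj}{Proj}
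\DeclareMathOperator*{\colim}{colim}

\title{Homotopy invariance of configuration spaces of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ordered and unordered configuration spaces of a closed simply connected topological $4$-manifold depend only on its homotopy type. In particular, $\CP$ and Freedman's Chern manifold, which are not homeomorphic, have homotopy equivalent configuration spaces for every number of points. The equivalences are built one prime at a time, by reducing a del Pezzo surface modulo $2$ or $3$, where it becomes universally homeomorphic to a weighted projective plane.
\end{abstract}

\section{Introduction}

The little cubes operad and Voronov's Swiss Cheese operad \cite{Vor} organize the configuration spaces of Euclidean space and of a half-space. Combinatorial models, such as Quesney's relative lattice path operad \cite{Que}, show that these local configuration spaces can be recovered from data that contain no geometry. The global version of this question is the \emph{homotopy invariance conjecture}: if $M$ is a closed simply connected manifold, then the homotopy type of the space $F_k(M)$ of $k$ distinct ordered points in $M$ should depend only on the homotopy type of $M$. The purpose of this paper is to prove the conjecture in dimension four.

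\medskip

Longoni and Salvatore \cite{LS} showed that simple connectivity cannot be dropped. The known positive results concern the loop space of $F_k(M)$ \cite{Lev}, its stable homotopy type \cite{AK,Knu} and its real homotopy type \cite{Idr19,CW}. Integrally, Idrissi \cite{Idr26} has recently proved invariance for $k\leq c$ points in $c$-connected smooth manifolds, and invariance of a fixed Postnikov truncation for all $k$; his introduction surveys the earlier work. Cirici and Horel \cite{CH} use \'etale methods to model the tame homotopy type of configuration spaces of certain smooth varieties.

Four is the first dimension in which the conjecture is not a consequence of the classification of manifolds. By Freedman's theorem \cite{Fre}, each odd unimodular form is carried by exactly two closed simply connected oriented $4$-manifolds. They are homotopy equivalent, and they are distinguished by the Kirby--Siebenmann invariant. The simplest pair consists of $\CP$ and the non-smoothable \emph{Chern manifold} $\Ch$.

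\begin{theo}\label{th: main}
Let $M$ and $N$ be homotopy equivalent closed simply connected topological $4$-manifolds. For every $k\geq 1$ there is an $\Sk$-equivariant homotopy equivalence $F_k(M)\simeq F_k(N)$. In particular, the unordered configuration spaces of $M$ and $N$ are homotopy equivalent.
\end{theo}

We know of no earlier example of two non-homeomorphic closed simply connected manifolds all of whose configuration spaces are homotopy equivalent. We do not address the conjecture in dimensions five and higher.

The main step holds with no assumption on the fundamental group.

\begin{theo}\label{th: cochains}
Let $W$ be a closed connected oriented topological $4$-manifold and let $p$ be a prime. There are equivalences of $E_\infty$-algebras
\[
C^*(F_k(W\#\CP);\Fp)\simeq C^*(F_k(W\#\Ch);\Fp),\qquad k\geq 0,
\]
coherently compatible with permuting and forgetting points.
\end{theo}

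A homotopy equivalence does not act on configuration spaces because it is not injective. In characteristic $\ell$, however, a purely inseparable map is injective whatever its degree. Up to collapsing a contractible piece, $\Ch$ is the singular surface
\[
\{u^2+v^3=x^5y\}\subset \mathbb{P}(1,1,2,3).
\]
For $\ell=2$ or $3$, both this surface and $\mathbb{P}^2$ are covers of degree $\ell$ of $\mathbb{P}(1,1,\ell)$, and both covers become purely inseparable modulo $\ell$. We show that reduction modulo $\ell$ does not change the mod $p$ cochains of the configuration spaces, for $p\neq \ell$. The summand $W$ is not algebraic; it is carried along as a constructible sheaf with a defect at one point.

Inseparable maps were used to produce homotopy equivalences in characteristic zero by Quillen \cite{Qui} and Friedlander \cite{Fri}. The sheaves that we use are a variant of the factorization algebras of Beilinson and Drinfeld \cite{BD}. The passage from the primes to the integers follows the method of Sullivan \cite{Sul} and Wilkerson \cite{Wil}.

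\paragraph{Outline of the paper.}
Section \ref{sec: prel} fixes conventions and states the results that we quote.\\
Section \ref{sec: fact} introduces factorizable systems, and shows that they can be glued, reduced modulo $\ell$ and moved by a change of coordinates.\\
Section \ref{sec: surface} applies this to the surface above and proves Theorem \ref{th: cochains}.\\
In Section \ref{sec: split} we show that, as far as one prime is concerned, a simply connected $4$-manifold with odd form splits off a projective plane. This gives the $p$-complete form of Theorem \ref{th: main}.\\
Section \ref{sec: integral} assembles the primes.

\section{Preliminaries}\label{sec: prel}

Manifolds are topological and $p$ is a prime. We write $C^*(-)$ for the $E_\infty$-algebra of $\Fp$-cochains, and \emph{acyclic} means $\Fp$-acyclic. Let $\FI$ be the category of finite sets and injections. For $J\in\FI$, let $F_J(M)\subset M^J$ be the space of injective maps; these form a functor $F_\bullet(M)$ on $\FI^{\mathrm{op}}$. All diagrams are homotopy coherent and all functors on sheaves are derived.

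\subsection{Four-manifolds}

We use the following results of Freedman and Quinn \cite{Fre}, \cite[\S\S 9.3, 10.1--10.4]{FQ}. The Kirby--Siebenmann invariant $\ks\in\Z/2$ vanishes on smooth manifolds and is additive under gluing along the boundary.
\begin{itemize}
\item[(F1)] Let $M,N$ be closed, oriented and simply connected, with $\ks M=\ks N$. Every isometry $H^2(N;\Z)\to H^2(M;\Z)$ is induced by a homeomorphism. If the intersection form is even, it determines $\ks$.
\item[(F2)] Every integral homology $3$-sphere bounds a compact contractible $4$-manifold. The Kirby--Siebenmann invariant of the latter is the Rochlin invariant of its boundary.
\item[(F3)] Let $R$ be compact, oriented and simply connected, with odd intersection form. There is a manifold $*R$ with the same boundary and with $\ks(*R)=\ks(R)+1$, and an oriented homotopy equivalence $*R\to R$ relative to the boundary (see also \cite[Proposition 4.16]{CPP}).
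\end{itemize}

\subsection{Completion}\label{sec: Mandell}

Let $X$ be a connected space with finite-dimensional $\Fp$-homology groups and with $H_1(X;\Fp)=0$. Its completion $X^\wedge_p$ is simply connected and has the same $\Fp$-homology \cite[VII.3.2]{BK}. By Mandell's theorem \cite{Man} (see also \cite[\S 3.5]{Lur}), the functor $C^*(-)\otimes\overline{\mathbb F}_p$ is fully faithful on such completions. Hence an equivalence between the cochains of two diagrams of such spaces induces an equivalence between the completed diagrams.

\subsection{\'Etale sheaves}

Let $X$ be a separated scheme of finite type over an algebraically closed field in which $p$ is invertible. We denote by $\Alg(X)$ the $\infty$-category of commutative algebras in the derived category of \'etale $\Fp$-sheaves on $X$, and by $\one$ the constant sheaf. \emph{Constructible} complexes are bounded.
\begin{itemize}
\item[(E1)] Over $\C$, constructible complexes on $X$ are equivalent to algebraically constructible complexes on $X(\C)$, compatibly with tensor products and with direct and inverse images \cite[\S 6.1.2]{BBD}.
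\item[(E2)] A universal homeomorphism induces an equivalence of \'etale topoi \cite[VIII.1.1]{SGA4}.
\item[(E3)] Let $\ell\neq p$ and let $V$ be the integral closure of $\Z_\ell$ in $\overline{\Q}_\ell$. Identify its fraction field with $\C$ and denote its residue field by $\kappa$. For $\ca X$ separated and of finite presentation over $V$, the nearby cycle functor $\Psi$ takes complexes on $\ca X_\C$ to complexes on $\ca X_\kappa$, and is lax symmetric monoidal. It preserves constructible complexes. On these it commutes with restriction to open subschemes, proper direct images, external tensor products and Verdier duality. The unit $\one\to\Psi\one$ is an equivalence on the smooth locus. See \cite[\S 4]{Ill} and \cite[\S 4]{HS}.
\item[(E4)] A complex on $Z\times T$ that is pulled back from a constructible complex on $Z$ is locally acyclic over $T$. The direct image of a locally acyclic constructible complex along a proper map to $T$ has locally constant cohomology sheaves \cite[Th.\ finitude, 2.16 and Appendix]{Del}.
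\end{itemize}

\subsection{Collapsing an acyclic piece}

The next lemma is a homological form of Raptis's invariance under cell-like maps (see the introduction of \cite{Idr26}).

\begin{lem}\label{lem: collapse}
Let $M$ be an oriented $4$-manifold without boundary, let $A\subset M$ be a compact acyclic submanifold of codimension zero, and let $\rho:M\to M/A$ be the quotient map. Both maps
\[
F_J(M)\longleftarrow(\rho^J)^{-1}F_J(M/A)\longrightarrow F_J(M/A)
\]
induce isomorphisms in $\Fp$-cohomology.
\end{lem}
\begin{proof}
The right-hand map is proper with acyclic fibres, so the Vietoris--Begle theorem applies. The left-hand map is an open inclusion of oriented manifolds. By Poincar\'e duality, it suffices to show that its complement has no compactly supported cohomology. This complement is stratified by the spaces $F_S(A)\times F_{J\setminus S}(M\setminus A)$, for $S\subset J$ with $|S|\geq 2$. Now $H^*_c(F_S(A))$ is the cohomology of $A^S$ relative to the union of its diagonals. It vanishes because $A^S$ and all the intersections of diagonals are powers of $A$, hence acyclic.
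\end{proof}

\section{Factorizable systems}\label{sec: fact}

\subsection{Definition and gluing}

Let $X$ be separated and of finite type over a variety $S$; in most cases $S$ is a point. Powers $X^J$ are taken over $S$. A \emph{system} on $X$ is a family of algebras $\ca A_J\in\Alg(X^J)$, together with coherent maps from the pullback of $\ca A_{J'}$ to $\ca A_J$ for the injections $J'\to J$. Formally, it is a section of the cocartesian fibration over $\FI$ with fibres $\Alg(X^J)$. We omit these pullbacks from the notation. The global sections $R\Gamma(X^J,\ca A_J)$ form a functor $\Gamma(\ca A)$ from $\FI$ to $E_\infty$-algebras.

For $J=J_1\sqcup J_2$, let $U(J_1,J_2)\subset X^J$ be the open subscheme on which $x_a\neq x_b$ for all $a\in J_1$ and $b\in J_2$. The tensor product is the coproduct of algebras, so a system comes with maps $\ca A_{J_1}\boxtimes\ca A_{J_2}\to\ca A_J$.

\begin{de}
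A system $\ca A$ is \emph{factorizable} if $\ca A_\emptyset=\one$ and each map $\ca A_{J_1}\boxtimes\ca A_{J_2}\to\ca A_J$ is an equivalence over $U(J_1,J_2)$. We denote by $\Fact(X)$ the space of factorizable systems.
\end{de}

\begin{lem}\label{lem: gluing}
For an open cover $X=X_1\cup X_2$, restriction is an equivalence
\[
\Fact(X)\longrightarrow\Fact(X_1)\times_{\Fact(X_1\cap X_2)}\Fact(X_2).
\]
\end{lem}
\begin{proof}
The space $\Fact(X)$ is the limit of the spaces $\Fact_n(X)$ defined using only sets of cardinality at most $n$, and $\Fact_0(X)$ is a point. It suffices to prove the gluing property for the fibres of $\Fact_n\to\Fact_{n-1}$.

Let $\ca A\in\Fact_{n-1}(X)$ and $J=\{1,\dots,n\}$. An extension of $\ca A$ to cardinality $n$, as a system, is an $\mathfrak S_n$-equivariant algebra $\ca A_J$ under the algebra
\[
\ca L=\colim_{J'\subsetneq J}\ca A_{J'}\in\Alg(X^J).
\]
Let $J=J_1\sqcup J_2$ with both parts non-empty. Over $U(J_1,J_2)$ we have $\ca A_{J'}=\ca A_{J'\cap J_1}\otimes\ca A_{J'\cap J_2}$ for all $J'\subsetneq J$. This says that the diagram $J'\mapsto\ca A_{J'}$ is left Kan extended from the subsets contained in $J_1$ or in $J_2$. Therefore $\ca L=\ca A_{J_1}\boxtimes\ca A_{J_2}$ over $U(J_1,J_2)$. These open sets cover the complement of the small diagonal $\delta\subset X^J$. So the extension is factorizable if and only if $\ca L\to\ca A_J$ is an equivalence away from $\delta$.

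The spaces of algebras under $\ca L$ with this property form a Zariski sheaf on $X^J$, and this sheaf is contractible on open sets that miss $\delta$. Since $\delta\subset X_1^J\cup X_2^J$ and $X_1^J\cap X_2^J=(X_1\cap X_2)^J$, its global sections satisfy the gluing property. We conclude by taking homotopy fixed points for $\mathfrak S_n$.
\end{proof}

Let $j:F_J(X)\to X^J$ be the complement of the diagonals. A system is \emph{standard} if the maps $\one\to j^*\ca A_J$ and $\ca A_J\to j_*j^*\ca A_J$ are equivalences for all $J$. Such a system is canonically equivalent to $j_*\one$, so the space of standard systems is contractible.

A \emph{chart} of $X$ is an open immersion $\Aff^2_S\subset X$. We denote its origin by $o$.

\begin{de}
A \emph{system with a defect at $o$} is a factorizable system whose restriction to $X\setminus o$ is standard.
\end{de}

Lemma \ref{lem: gluing}, applied to the cover by $X\setminus o$ and the chart, gives:

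\begin{cor}\label{cor: chart}
Suppose that the standard system on $X\setminus o$ is factorizable. Then restriction is an equivalence from the space of systems with a defect at $o$ on $X$ to the space of such systems on the chart.
\end{cor}

We write $\ca A_1$ for the algebra on $X$ attached to a one-element set. When $S$ is a point, we shall keep track of the two maps
\begin{equation}\label{eq: two maps}
R\Gamma(X,\one)\longrightarrow R\Gamma(X,\ca A_1)\longrightarrow(\ca A_1)_o.
\end{equation}

\subsection{The system of a connected sum}

Let $W$ be a closed connected oriented $4$-manifold and let $W_0$ be the complement of an open ball in it. Fix a connected sum $W\#\C^2$ and a map $W\#\C^2\to\C^2$ that collapses $W_0$ to the origin and is a homeomorphism elsewhere.

Let $X$ be a complex projective surface with a chart. Assume that $X$ is smooth, or that it has a single singular point $s$ whose link is an integral homology sphere. In the second case, let $\wid X$ be the manifold obtained by replacing a conical neighbourhood of $s$ by a contractible manifold $\Delta$, using (F2). In the first case let $\wid X=X(\C)$. Forming the connected sum in the chart, we obtain a map
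\[
\rho:W\#\wid X\longrightarrow X(\C)
\]
that collapses $W_0$ to $o$, collapses $\Delta$ to $s$, and is a homeomorphism elsewhere. Let $\ca A^X_J$ be the direct image of the constant sheaf under $F_J(W\#\wid X)\to X(\C)^J$.

\begin{prop}\label{prop: sum}
The algebras $\ca A^X_J$ are constructible. Through \textup{(E1)} they form a system $\ca A^X$ with a defect at $o$, and
\[
\Gamma(\ca A^X)=C^*(F_\bullet(W\#\wid X)),\qquad(\ca A^X_1)_o=C^*(W_0).
\]
The restriction $\ca A^{\mathrm{loc}}$ of this system to the chart does not depend on $X$.
\end{prop}
\begin{proof}
Consider a point of $X(\C)^J$. Let $J=J_1\sqcup\dots\sqcup J_r$ be the partition according to equal coordinates, and let $O_1,\dots,O_r$ be disjoint conical neighbourhoods of these coordinates. The stalk of $\ca A^X_J$ is the cohomology of $\prod_iF_{J_i}(\rho^{-1}O_i)$. It is finite-dimensional and does not change when the $O_i$ shrink. The K\"unneth formula now shows that the system is factorizable. Lemma \ref{lem: collapse}, applied to $\Delta\subset\rho^{-1}O_i$, shows that it is standard away from $o$.

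Stratify $X^J$ according to which coordinates are equal to one another, to $o$ or to $s$. Locally along a stratum, $\ca A^X_J$ is an external product. Each factor is the restriction of some $\ca A^X_{J_i}$ either to a point or to the small diagonal of a ball that misses $o$ and $s$. In the latter case it is locally constant, by translation invariance. Hence $\ca A^X_J$ is constructible. The other assertions hold by construction.
\end{proof}

\subsection{Reduction modulo $\ell$}

We use the notation of (E3). Being lax monoidal and equipped with base change maps, $\Psi$ takes systems on $\ca X_\C$ to systems on $\ca X_\kappa$.

\begin{prop}\label{prop: nearby}
Let $\ca X$ be projective over $V$, with a chart $\Aff^2_V$. Suppose that $\ca X(\C)$ is an oriented homology $4$-manifold and that $\one\to\Psi\one$ is an equivalence on $\ca X_\kappa$. If $\ca A$ is a constructible system with a defect at $o$ on $\ca X_\C$, then $\Psi\ca A$ is such a system on $\ca X_\kappa$, and $\Gamma(\Psi\ca A)\simeq\Gamma(\ca A)$.
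\end{prop}
\begin{proof}
By (E3), the system $\Psi\ca A$ is constructible, is factorizable and has the same global sections as $\ca A$. Since $\Psi$ commutes with open restrictions, it remains to show that $\Psi(j_*\one)$ is standard.

By the K\"unneth formula, $\Psi\one=\one$ on every power of $\ca X$. In particular $j^*\Psi(j_*\one)=\one$. The sheaf $j_!\one$ is the total fibre of the cube formed by the constant sheaves on the intersections of the diagonals $\{x_a=x_b\}$. Each of these intersections is a power of $\ca X$, so $\Psi(j_!\one)=j_!\one$. Let $\mathbb D$ denote Verdier duality. The dualizing complex of $\ca X_\C^J$ is $\one[4|J|]$, so $j_*\one=\mathbb D(j_!\one)[-4|J|]$ on the generic fibre. Thus
\[
\Psi(j_*\one)\simeq\mathbb D(\Psi j_!\one)[-4|J|]\simeq\mathbb D(j_!\one)[-4|J|].
\]
The dual of an extension by zero is a direct image under $j$. Hence the map $\Psi(j_*\one)\to j_*j^*\Psi(j_*\one)$ is an equivalence.
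\end{proof}

Base change along the section $o$ gives a map
\begin{equation}\label{eq: stalk}
(\Psi\ca A_1)_o\longrightarrow(\ca A_1)_o,
\end{equation}
which depends only on the restriction of $\ca A$ to the chart. Together with the specialization map $R\Gamma(\ca X_\kappa,\one)\to R\Gamma(\ca X_\C,\one)$, it makes the equivalence of Proposition \ref{prop: nearby} compatible with \eqref{eq: two maps}.

\subsection{Change of coordinates}

The following proposition plays the role of the independence of a connected sum from the choice of a disc.

\begin{prop}\label{prop: isotopy}
Let $P$ be a projective surface over $\kappa$ with a chart. Let $T$ be a smooth irreducible variety and let $(\varphi_t)_{t\in T}$ be an algebraic family of automorphisms of $\Aff^2$ that fix $o$. Let $\ca B$ be a constructible system with a defect at $o$ on $\Aff^2$. Suppose that, for $i=0,1$, we have a point $t_i\in T(\kappa)$ and a constructible system $\ca E^i$ with a defect at $o$ on $P$ whose restriction to the chart is $(\varphi_{t_i})_*\ca B$. Then
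\[
\Gamma(\ca E^0)\simeq\Gamma(\ca E^1),
\]
compatibly with the maps \eqref{eq: two maps} from $R\Gamma(P,\one)$ and to $(\ca B_1)_o$.
\end{prop}
\begin{proof}
We work over $S=T$. The standard system on $P\setminus o$ is constructible and factorizable, being a restriction of $\ca E^0$. By smooth base change its pullback to $(P\setminus o)\times T$ is standard, and the pullback of $\ca B$ to $\Aff^2\times T$ has a defect at $o\times T$. Apply $\varphi$ to the latter. By Corollary \ref{cor: chart}, the result extends to a system $\ca E$ with a defect at $o\times T$ on $P\times T$. By the same corollary, the fibre of $\ca E$ at $t_i$ is $\ca E^i$.

The scheme $P^J\times T$ is covered by the open sets
\[
U(J_1,J_2)\cap\big((\Aff^2)^{J_1}\times(P\setminus o)^{J_2}\times T\big),\qquad J=J_1\sqcup J_2;
\]
for a given point, take for $J_1$ the set of coordinates equal to $o$. On such an open set, $\ca E_J=\ca E_{J_1}\boxtimes\ca E_{J_2}$. After applying $\varphi^{-1}$ to the coordinates in $J_1$, this complex is pulled back from a constructible complex on $(\Aff^2)^{J_1}\times(P\setminus o)^{J_2}$. By (E4), $\ca E_J$ is locally acyclic over $T$, and its direct image on $T$ has locally constant cohomology.

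These direct images form an $\FI$-diagram of algebras on $T$ whose stalk at $t_i$ is $\Gamma(\ca E^i)$. Cospecialization identifies both stalks with the stalk at a geometric generic point. It is multiplicative and natural. It is the identity on the direct image of $\one$ and on $\ca E_1|_{o\times T}$, which are constant with values $R\Gamma(P,\one)$ and $(\ca B_1)_o$. This gives the stated compatibility.
\end{proof}

\section{The Chern manifold in characteristic $2$ and $3$}\label{sec: surface}

\subsection{Two covers of a weighted plane}

Choose $\ell\in\{2,3\}$ different from $p$, and let $e$ be the other element of $\{2,3\}$. Give $x,y,v$ the degrees $1,1,\ell$, and define
\begin{align*}
\ca P&=\Proj V[x,y,v],\\
\ca X&=\Proj V[x,y,v,u]/(u^\ell-v), &&\deg u=1,\\
\ca Y&=\Proj V[x,y,v,u]/(u^\ell+v^e-x^5y), &&\deg u=e.
\end{align*}
Thus $\ca X=\mathbb P^2_V$. We write $X$ and $Y$ for the generic fibres of $\ca X$ and $\ca Y$.

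The last two rings are free of rank $\ell$ over the first one. This gives finite surjective maps $q_X:\ca X\to\ca P$ and $q_Y:\ca Y\to\ca P$. Modulo $\ell$, the $\ell$-th power of any element of either ring lies in $\kappa[x,y,v]$. Therefore \emph{$q_X$ and $q_Y$ are universal homeomorphisms on the special fibres}.

In each of the three schemes, the open set $x\neq 0$ is a chart. Setting $x=1$, we take the coordinates $(y,v)$ on $\ca P$, the coordinates $(u,y)$ on $\ca X$ and the coordinates $(u,v)$ on $\ca Y$. In these charts,
\begin{equation}\label{eq: charts}
q_X=\varphi_0\circ\Phi\quad\text{and}\quad q_Y=\varphi_1\circ\Phi,
\end{equation}
where
\[
\Phi(a,b)=(a^\ell,b),\qquad\varphi_0(a,b)=(b,a),\qquad\varphi_1(a,b)=(a+b^e,b).
\]
Both $\varphi_0$ and $\varphi_1$ belong to the family of automorphisms $(a,b)\mapsto g(a+tb^e,b)$, which is parametrized by $(g,t)\in T=\mathrm{GL}_2\times\Aff^1$.

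\begin{lem}\label{lem: Y}
\begin{enumerate}
\item The sheaf $\ca O(1)$ is invertible on $\ca Y$, and $\ca Y$ is smooth over $V$ away from the section $s=\{x=v=u=0\}$. The link of $s$ in $Y(\C)$ is the Poincar\'e sphere.
\item We have $H^*(Y(\C);\Z)=\Z[h]/(h^3)$ with $h=c_1(\ca O(1))$, and $\wid Y$ is homeomorphic to $\Ch$.
\item The map $\one\to\Psi\one$ is an equivalence on $\ca Y_\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
1. At a non-zero point of the affine cone, either $x\neq 0$, or $y\neq 0$, or $uv\neq 0$. Since $e$ and $\ell$ are coprime, $\mathbb G_m$ acts freely there. So $\ca O(1)$ is invertible and smoothness can be checked on the cone. The derivatives of the equation with respect to $v$ and $y$ are $ev^{e-1}$ and $-x^5$, and $e$ is a unit of $V$. They vanish on $\ca Y$ only along $s$. Near $s$ the equation reads $u^\ell+v^e=x^5$, which is the $E_8$ singularity.

2. The complement of the chart $\C^2$ is the reduced curve $\{x=0\}$. It is parametrized bijectively by $\mathbb P^1$, with coordinates $(y:w)$, through $v=\pm w^\ell$ and $u=\pm w^e$ for suitable signs. So it is a $2$-sphere on which $\ca O(1)$ has degree one. The exact sequence of the pair shows that $H^2=\Z h$, that $H^4=\Z$ and that the odd cohomology vanishes. The curve is the divisor of a section of $\ca O(1)$, so $h^2=1$.

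The surface $Y$ is normal and contains $\C^2$ as a dense open set, so $Y(\C)$ is simply connected. By van Kampen's theorem, so is $\wid Y$. The form of $\wid Y$ is $\langle 1\rangle$. Its Kirby--Siebenmann invariant is the Rochlin invariant of the Poincar\'e sphere, which is $1$.

3. By (E3), the cone of $\one\to\Psi\one$ is supported at the single point $s$. Its global sections form the cone of the specialization map $H^*(\ca Y_\kappa;\Fp)\to H^*(Y;\Fp)$. This map is onto, because $h$ is in its image. By (E2), applied to $q_Y$ and $q_X$, its source is isomorphic to $H^*(\mathbb P^2_\kappa;\Fp)$, which has dimension three. So the map is an isomorphism and the cone vanishes.
\end{proof}

\subsection{Comparison of the two covers}

\begin{proof}[Proof of Theorem \ref{th: cochains}]
Proposition \ref{prop: sum} provides systems $\ca A^X$ and $\ca A^Y$ with the same restriction $\ca A^{\mathrm{loc}}$ to the charts. Proposition \ref{prop: nearby} applies to $\ca X$, which is smooth, and to $\ca Y$, by Lemma \ref{lem: Y}. By (E2),
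\[
\ca E^0=(q_X)_*\Psi\ca A^X\quad\text{and}\quad\ca E^1=(q_Y)_*\Psi\ca A^Y
\]
are constructible systems with a defect at $o$ on $\ca P_\kappa$. Likewise $\ca B=\Phi_*\Psi\ca A^{\mathrm{loc}}$ is such a system on $\Aff^2_\kappa$. By \eqref{eq: charts}, the restriction of $\ca E^i$ to the chart is $(\varphi_i)_*\ca B$. Proposition \ref{prop: isotopy} gives the middle equivalence in
\begin{equation}\label{eq: chain}
C^*(F_\bullet(W\#\CP))\simeq\Gamma(\ca E^0)\simeq\Gamma(\ca E^1)\simeq C^*(F_\bullet(W\#\wid Y)),
\end{equation}
and the outer ones come from Propositions \ref{prop: sum} and \ref{prop: nearby}. Finally $\wid Y\cong\Ch$.
\end{proof}

We also need the effect of this equivalence on $H^2$. Write $h$ for $c_1(\ca O(1))$ on both $\CP$ and $\wid Y$. Then the group $H^2(-;\Z_p)$ of either connected sum is $H^2(W;\Z_p)\oplus\Z_ph$.

\begin{prop}\label{prop: H2}
If $H_1(W;\Fp)=0$, there is an equivalence of diagrams
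\[
F_\bullet(W\#\CP)^\wedge_p\simeq F_\bullet(W\#\wid Y)^\wedge_p
\]
whose one-point component $f$ induces the identity of $H^2(W;\Z_p)\oplus\Z_ph$.
\end{prop}
\begin{proof}
In dimension four $\pi_1F_J(M)=(\pi_1M)^J$. So Section \ref{sec: Mandell} applies to \eqref{eq: chain} and gives the equivalence.

On one-point configurations, \eqref{eq: chain} commutes with the maps from $R\Gamma(\ca P_\kappa,\one)$. By \eqref{eq: stalk}, it also commutes with the maps to $C^*(W_0)$. The specialization map $R\Gamma(\ca P_\kappa,\one)\to C^*(\ca P(\C))$ is an equivalence. Indeed, this holds for $\ca X$, and $q_X$ is an isomorphism in $\Fp$-cohomology on both fibres; on the generic fibre it is the quotient of $\CP$ by $\mu_\ell$, and $\ell\neq p$. By full faithfulness, $f$ commutes up to homotopy with the maps from $(W_0)^\wedge_p$ and to $\ca P(\C)^\wedge_p$.

The class $c_1(\ca O(\ell))$ on $\ca P(\C)$ pulls back to $\ell h$ on both manifolds, so $f^*h=h$. Hence $f^*$ preserves the annihilator of $h$ in $H^2$, which is $H^2(W;\Z_p)$. This summand restricts isomorphically to $H^2(W_0;\Z_p)$, so $f^*$ is the identity on it.
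\end{proof}

\section{Splitting off a projective plane}\label{sec: split}

A definite odd form need not contain a vector of square $\pm1$. We get around this by a topological version of the passage to a neighbouring lattice.

\begin{lem}\label{lem: vector}
Let $Q$ be an odd unimodular form that is not negative definite. There are an integer $m\geq 1$ prime to $2p$ and a primitive vector $w$ with $Q(w,w)=m^2$.
\end{lem}
\begin{proof}
This is clear in rank one. Odd unimodular forms of a given rank and signature form a single genus \cite[Chapter 15]{CS}, so $Q$ is in the genus of a diagonal form that represents $1$. The quadric $Q(z,z)=1$ therefore has a rational point, a point over $\Z_2$ and a point over $\Z_p$. A smooth quadric with a rational point satisfies weak approximation. So there is a rational point $z$ that is integral at $2$ and at $p$. Write $z=w/m$ with $w$ integral and $m\geq1$ minimal. If $c$ divides $w$, then $c^2$ divides $m^2$, so $c=\pm1$ by minimality.
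\end{proof}

\begin{theo}\label{th: padic}
Let $M$ and $N$ be closed oriented simply connected $4$-manifolds and let $\theta:H^2(N;\Z)\to H^2(M;\Z)$ be an isometry. For every prime $p$ there is an equivalence of diagrams
\[
f_p:F_\bullet(M)^\wedge_p\longrightarrow F_\bullet(N)^\wedge_p
\]
whose one-point component induces $\theta\otimes\Z_p$.
\end{theo}
\begin{proof}
By (F1), we may suppose that $\ks M\neq\ks N$, so that the common form $Q$ is odd. Reversing both orientations if necessary, we suppose that $Q$ is not negative definite. By (F1) again, any two choices of $\theta$ differ by a self-homeomorphism of $M$. So it is enough to treat one integral isometry, which may depend on $p$. Choose $m$ and $w$ as in Lemma \ref{lem: vector}.

\medskip
\emph{Step 1: a decomposition of the two projective planes.}
The plane curve $y^{m-1}z=x^m$ is a $2$-sphere of degree $m$ with at most one singular point. A regular neighbourhood $R$ of it is obtained from the $4$-ball by attaching a $2$-handle along a knot $K$, with framing $m^2$. Write $\CP=R\cup_\Sigma C$. Then $H_1(\Sigma;\Z)=\Z/m^2$. By duality, the only non-zero reduced homology group of $C$ is $H_1(C;\Z)=\Z/m$. Hence $C$ is acyclic and $\Sigma$ is an $\Fp$-homology sphere.

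Since $m$ is odd, (F3) provides a manifold $*R$ and a homotopy equivalence $*R\cup C\to\CP$. Its source has $\ks=1$. By (F1) we can identify $*R\cup C$ with $\wid Y$ in such a way that this homotopy equivalence pulls $h$ back to $h$.

\medskip
\emph{Step 2: a decomposition of $M$ and $N$.}
Extend $w$ to a basis. Choose a framed link in $S^3$ whose linking matrix is the matrix of $Q$ in this basis, and whose first component is $K$. Attach $2$-handles to the $4$-ball along this link. The boundary of the result is a homology sphere, which we cap off using (F2). We obtain a closed simply connected manifold $M_0=R\cup_\Sigma E$ with form $Q$. Let $M_1=*R\cup_\Sigma E$. There is a homotopy equivalence $g:M_1\to M_0$ that is the identity on $E$, and $\ks M_1\neq\ks M_0$. By (F1), and by symmetry, we may assume that $M=M_0$ and $N=M_1$.

\medskip
\emph{Step 3: exchanging acyclic pieces.}
Let $W=(-C)\cup_\Sigma E$. The Mayer--Vietoris sequences of $M_0$ and $W$ give $H_1(W;\Fp)=0$. Let $\Sigma_0$ be the complement of an open $3$-disc in $\Sigma$, and let $\natural$ denote boundary connected sum along this disc. Thickening $\Sigma$ in $M_0$ gives the first of the decompositions
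\[
M_0=(R\,\natural\,E)\cup(\Sigma_0\times[0,1]),\qquad W\#\CP=(R\,\natural\,E)\cup(C\,\natural\,{-C}).
\]
For the second, form the connected sum along balls that meet $\Sigma$ in the chosen disc, and identify their boundaries by reflection in $\Sigma$.

Both $\Sigma_0\times[0,1]$ and $C\,\natural\,{-C}$ are acyclic, and collapsing them gives the same space. Lemma \ref{lem: collapse} therefore yields a zig-zag of $\Fp$-homology equivalences between the diagrams $F_\bullet(M_0)$ and $F_\bullet(W\#\CP)$. Replacing $R$ by $*R$, we get such a zig-zag between $F_\bullet(M_1)$ and $F_\bullet(W\#\wid Y)$. Combining these with Proposition \ref{prop: H2} gives an equivalence $f_p:F_\bullet(M_0)^\wedge_p\to F_\bullet(M_1)^\wedge_p$.

\medskip
\emph{Step 4: the effect on $H^2$.}
Take coefficients in $\Z_p$. Restriction identifies $H^2$ of each of the four closed manifolds with $H^2(R)\oplus H^2(E)$ or with $H^2(*R)\oplus H^2(E)$, and the zig-zags respect these identifications. In the connected sums, $H^2(W)$ corresponds to $H^2(E)$, and $h$ corresponds to a generator of the other summand. By Proposition \ref{prop: H2} and the last sentence of Step 1, the map $f_p^*$ is inverse to $g^*\otimes\Z_p$. So it is induced by an integral isometry, as required.
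\end{proof}

\section{From the primes to the integers}\label{sec: integral}

Let $M$ and $N$ be as in Theorem \ref{th: main}. Orient them so that a homotopy equivalence induces an isometry $\theta$. By (F1), we may assume that the second Betti number $b$ is positive. Fix $k$, and let $Z=F_k(M)$ and $Z'=F_k(N)$. These spaces are simply connected and of finite type. Theorem \ref{th: padic} gives $\Sk$-equivariant equivalences $f_p:Z^\wedge_p\to(Z')^\wedge_p$ that commute with the projections.

\subsection{The homotopy groups}

Let $L_*\subset\pi_*(Z)\otimes\Q$ be the subspace generated by $\pi_2$ under Whitehead products.

\begin{lem}\label{lem: generation}
We have $\pi_2(Z)=\pi_2(M)^k$. If $b\geq 2$, then $L_*=\pi_*(Z)\otimes\Q$. If $b=1$, the first projection embeds $(\pi_*(Z)\otimes\Q)/L_*$ in $\pi_5(M)\otimes\Q$.
\end{lem}
\begin{proof}
The diagonals have codimension four. So $H^i(M^k,Z;\Z)=0$ for $i<4$, which gives the first assertion, and $H^4(M^k,Z;\Z)$ is free on the diagonals. Their classes in $H^4(M^k;\Q)$ are linearly independent because $b>0$. Hence $H^3(Z;\Q)=0$, and Whitehead's exact sequence gives $L_3=\pi_3(Z)\otimes\Q$.

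For $k\geq 2$, the fibre of $F_k(M)\to F_{k-1}(M)$ is a wedge of $2$-spheres and $3$-spheres. Its rational homotopy is generated in degrees $2$ and $3$, so it maps into $L_*$. Moreover $L_*$ maps onto the corresponding subspace for $F_{k-1}(M)$, since $\pi_2$ does. By the long exact sequence and induction on $k$, the quotient by $L_*$ embeds in the corresponding quotient for $M$. If $b\geq2$, the latter is zero, because the inclusion of the $2$-skeleton of $M$ is onto in rational homotopy \cite[Th\'eor\`eme 5.1]{HL}. If $b=1$, then $M\simeq\CP$ and the quotient is $\pi_5(M)\otimes\Q$.
\end{proof}

Filter $\pi_n(Z)$ by $T_n\subset K_n\subset\pi_n(Z)$, where $T_n$ is the torsion subgroup and $K_n$ is the preimage of $L_n$. Do the same for $Z'$. The maps $f_p$ preserve Whitehead products, so they preserve these filtrations after tensoring with $\Z_p$.

\begin{lem}\label{lem: graded}
There are $\Sk$-equivariant isomorphisms between the graded pieces of $\pi_n(Z)$ and those of $\pi_n(Z')$ which, for every $p$, become the maps induced by $f_p$ after tensoring with $\Z_p$.
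\end{lem}
\begin{proof}
On $T_n$, take the sum of the maps induced by the $f_p$ on the $p$-primary parts.

On $\pi_2$, every $f_p$ is induced by the same integral isomorphism, namely $k$ copies of the dual of $\theta$. The free graded Lie algebra on $\pi_2\otimes\Q$ maps onto both $L_*$ and $L'_*$. The two kernels agree after tensoring with $\Q_p$, so they agree. This gives an isomorphism $L_n\to L'_n$ that induces every $f_p$. It identifies the lattices $K_n/T_n$ and $K'_n/T'_n$, because it does so at every prime.

By Lemma \ref{lem: generation}, the torsion-free group $\pi_n(Z)/K_n$ is zero unless $b=1$ and $n=5$. In that case $M\simeq N\simeq\CP$. Since $\pi_4(\CP)=0$, the one-point component of $f_p$ is determined by its effect on $H^2$. So it is the completion of a homotopy equivalence that does not depend on $p$. This equivalence induces a rational isomorphism between the two quotients, and it identifies the lattices for the same reason as before.

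Equivariance follows in each case from that of the $f_p$.
\end{proof}

\subsection{A Hasse principle}

An action on an abelian group is \emph{unipotent} if the group has a finite invariant filtration with trivial action on the quotients. In the next lemma, a hat denotes profinite completion.

\begin{lem}\label{lem: orbit}
Let a finitely generated nilpotent group $A$ act unipotently on a finitely generated abelian group $H$, and let $a,a'\in H$. Then $\{\alpha\in A\mid\alpha a=a'\}$ is dense in $\{\alpha\in\widehat A\mid\alpha a=a'\text{ in }\widehat H\}$.
\end{lem}
\begin{proof}
We use induction on the length of the filtration, and we may assume that the second set is non-empty. Let $H'$ be the last non-zero term. Apply the inductive hypothesis to $H/H'$. It allows us to translate $a'$ so that $a'-a\in H'$. It also shows that all solutions in $\widehat A$ then lie in the closure of the stabilizer $A'\subset A$ of $a$ modulo $H'$. On $A'$, the map $\alpha\mapsto\alpha a-a$ is a homomorphism to $H'$. Profinite completion is exact on finitely generated nilpotent groups, and subgroups of $H'$ are closed in the profinite topology. So $a'-a$ is in the image of this homomorphism, and the kernel of the homomorphism is dense in the kernel of its completion.
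\end{proof}

Consider a tower $\cdots\to X_1\to X_0=B\Sk$ in which $X_i\to X_{i-1}$ has fibre $K(G_i,n_i)$, where $n_i\geq2$ and $G_i$ is a finitely generated $\Z[\Sk]$-module. This fibration is classified by a class $a_i\in H^{n_i+1}(X_{i-1};G_i)$. Let $(X'_i)$ be a second such tower, with the same $G_i$ and $n_i$, and with classes $a'_i$.

\begin{prop}\label{prop: Hasse}
Suppose that, for every $p$, the fibrewise $p$-completions of the two towers over $B\Sk$ are equivalent by an equivalence that induces the identity on each $G_i\otimes\Z_p$. Then $X_i\simeq X'_i$ over $B\Sk$ for all $i$.
\end{prop}
\begin{proof}
Let $I_i$ be the set of homotopy classes of equivalences over $B\Sk$, between the towers truncated at stage $i$, that induce the identity on $G_1,\dots,G_i$. Let $\overline I_i$ be the product over $p$ of the corresponding sets for the completed towers. It carries its usual profinite topology \cite{Sul}, and it is non-empty by hypothesis. When the two towers are both $(X_i)$, these sets are groups, which we denote by $A_i$ and $\overline A_i$.

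An element of $I_{i-1}$ lifts to $I_i$ if and only if it pulls $a'_i$ back to $a_i$. Its lifts then form one orbit of $H^{n_i}(X_{i-1};G_i)$. The same holds for $\overline I_i$, with the cohomology groups replaced by their profinite completions, since the spaces are of finite type.

By induction on $i$, using the Serre spectral sequence of $X_i\to X_{i-1}$, the group $A_i$ acts unipotently on $H^n(X_i;G)$ for every $n$ and every finitely generated $\Z[\Sk]$-module $G$. The kernel of $A_i\to A_{i-1}$ is an equivariant quotient of $H^{n_i}(X_{i-1};G_i)$. It follows by induction that $A_i$ is finitely generated and nilpotent.

We now show by induction on $i$, for all pairs of towers, that $I_i$ has dense image in $\overline I_i$. This implies that $I_i$ is non-empty. The case $i=0$ is trivial. Let $\bar f\in\overline I_i$ have image $\bar g\in\overline I_{i-1}$. By induction there is an element $g_0\in I_{i-1}$, and $\overline A_{i-1}$ is a quotient of the profinite completion of $A_{i-1}$. Write $\bar g=g_0\bar\alpha$ with $\bar\alpha\in\overline A_{i-1}$. Then $\bar\alpha^*(g_0^*a'_i)=a_i$. By Lemma \ref{lem: orbit}, $\bar\alpha$ is a limit of elements $\alpha\in A_{i-1}$ that satisfy the same equation. Each $g_0\alpha$ lifts to $I_i$. The closure of the image of $I_i$ is compact, so it contains a lift of $\bar g$. This closure is stable under $H^{n_i}(X_{i-1};G_i)$, hence under its completion. So it contains $\bar f$.
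\end{proof}

\begin{proof}[Proof of Theorem \ref{th: main}]
The group $\Sk$ acts freely on $Z$, so $Z/\Sk$ has fundamental group $\Sk$ and universal cover $Z$. Refine the Postnikov tower of $Z/\Sk$ by adding each $\pi_n$ in three steps, with fibres given by $\pi_n/K_n$, $K_n/T_n$ and $T_n$. Do the same for $Z'/\Sk$. Use Lemma \ref{lem: graded} to identify the groups that occur in the two towers. The equivariant equivalences $f_p$ then verify the hypothesis of Proposition \ref{prop: Hasse}. Hence the Postnikov $n$-types of $Z/\Sk$ and $Z'/\Sk$ are equivalent over $B\Sk$, for every $n$.

Take $n>4k$. Since $Z/\Sk$ is a manifold of dimension $4k$, this equivalence lifts to a map $Z/\Sk\to Z'/\Sk$ over $B\Sk$. The induced equivariant map $Z\to Z'$ is an isomorphism on homotopy groups in degrees at most $n$, and so on homology in degrees at most $4k$. Both spaces are simply connected and have no homology above degree $4k$. The map is therefore a homotopy equivalence. As the actions are free, it is an equivariant homotopy equivalence.
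\end{proof}

\begin{thebibliography}{SGA4}

\bibitem[AK]{AK} M. Aouina and J. R. Klein, \emph{On the homotopy invariance of configuration spaces}, Algebr. Geom. Topol. 4 (2004).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications 51, 2004.

\bibitem[BK]{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{On the $\ell$-adic homotopy type of configuration spaces}, arXiv:2606.31949.

\bibitem[CPP]{CPP} A. Conway, L. Piccirillo and M. Powell, \emph{$4$-manifolds with boundary and fundamental group $\Z$}, arXiv:2205.12774.

\bibitem[CS]{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, third edition, Springer, 1999.

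\bibitem[CW]{CW} R. Campos and T. Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. 23 (2023).

\bibitem[Del]{Del} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem[FQ]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[Fre]{Fre} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[Fri]{Fri} E. M. Friedlander, \emph{Exceptional isogenies and the classifying spaces of simple Lie groups}, Ann. of Math. 101 (1975).

\bibitem[HL]{HL} S. Halperin and J.-M. Lemaire, \emph{Suites inertes dans les alg\`ebres de Lie gradu\'ees}, Math. Scand. 61 (1987).

\bibitem[HS]{HS} D. Hansen and P. Scholze, \emph{Relative perversity}, arXiv:2109.06766.

\bibitem[Idr19]{Idr19} N. Idrissi, \emph{The Lambrechts--Stanley model of configuration spaces}, Invent. Math. 216 (2019).

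\bibitem[Idr26]{Idr26} N. Idrissi, \emph{Homotopy invariance of configuration spaces I: Highly connected manifolds}, arXiv:2612.11876.

\bibitem[Ill]{Ill} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[Knu]{Knu} B. Knudsen, \emph{Higher enveloping algebras}, Geom. Topol. 22 (2018).

\bibitem[Lev]{Lev} N. Levitt, \emph{Spaces of arcs and configuration spaces of manifolds}, Topology 34 (1995).

\bibitem[LS]{LS} R. Longoni and P. Salvatore, \emph{Configuration spaces are not homotopy invariant}, Topology 44 (2005).

\bibitem[Lur]{Lur} J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, preprint, 2011.

\bibitem[Man]{Man} M. A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001).

\bibitem[Que]{Que} A. Quesney, \emph{The relative lattice path operad}, Algebr. Geom. Topol. 18 (2018).

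\bibitem[Qui]{Qui} D. Quillen, \emph{Some remarks on \'etale homotopy theory and a conjecture of Adams}, Topology 7 (1968).

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305, Springer, 1972--73.

\bibitem[Sul]{Sul} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).

\bibitem[Vor]{Vor} A. A. Voronov, \emph{The Swiss-cheese operad}, Contemp. Math. 239 (1999).

\bibitem[Wil]{Wil} C. Wilkerson, \emph{Applications of minimal simplicial groups}, Topology 15 (1976).

\end{thebibliography}

\end{document}
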